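# Growth of monodromy groups of variations of Hodge structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be the monodromy group of a polarized integral variation of Hodge structure whose period image has dimension $d$. We prove that Γ has at least $q^{d-o(1)}$ elements whose singular values, measured to the base $q$, are dominated by the Hodge polygon. The exponent is optimal in every dimension and weight, even among thin groups. We also obtain the optimal exponent for the volume growth of horizontal subvarieties of period domains, a rigidity theorem over curves, and an arithmeticity criterion for families of abelian varieties.

## §0. Introduction

**0.1.** We begin with the classical case. The group $\mathrm{SL}(2,\mathbf Z)$ has about $q$ elements of norm at most $q^{1/2}$. For $\mathrm{Sp}(2m,\mathbf Z)$ the number is about $q^{m(m+1)/2}$. In both cases the exponent is the dimension of the corresponding moduli space of abelian varieties.

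**0.2.** Now let Γ be the monodromy group of any polarized integral variation of Hodge structure on a quasi-projective variety. Griffiths and Schmid [GS2] asked whether Γ is arithmetic. This fails in general ([DM], [BrT]; see [Sa]). The counting theorems for lattices then do not apply, and there remains the problem of how small Γ can be. The purpose of this paper is to determine the smallest possible rate of growth.

Let $w$ be the weight, let $p_1\ge\dots\ge p_n$ be the Hodge indices counted with multiplicity, and let $d$ be the dimension of the period image. Let $N(q)$ be the number of elements of Γ whose singular values $s_1\ge\dots\ge s_n$ satisfy
$$s_1\cdots s_r\le q^{(p_1-w/2)+\dots+(p_r-w/2)}\qquad(1\le r\le n).$$
This condition is an archimedean counterpart of Mazur's inequality between Newton and Hodge polygons. Our main result (Theorem 1.1.1) is
$$N(q)\ \ge\ c\,q^d(\log q)^{-A}.$$
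The exponent $d$ cannot be improved.

**0.3.** We also prove the following.

(1) A horizontal analytic subvariety of dimension $d$ of a period domain has volume growth at least $q^d$ (Theorem 1.1.2).

(2) Over a curve, $N(q)=q^{1+o(1)}$ forces Γ to be, up to finite index, a Fuchsian lattice in one factor of its Zariski closure (Theorem 1.1.3).

(3) A family of $m$-dimensional polarized abelian varieties, $m\ge2$, with more than $m^2/2$ moduli has arithmetic monodromy (Theorem 1.1.4). Thus the question of Griffiths and Schmid has a positive answer in this range.

**0.4.** For Hermitian symmetric domains, sharp lower bounds for volumes of subvarieties are due to Hwang and To [HT]. For the complex ball, the relation between critical exponents and compact subvarieties is studied in [DK] and [CMW]. For general period domains, Bakker and Tsimerman [BaT] proved exponential volume growth with an unspecified exponent. They used it to produce polynomially many group elements in their proof of the Ax–Schanuel theorem.

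Horizontally plurisubharmonic exhaustions go back to [GS1]. Liu and Shen [LS] obtain bounded ones from small negative powers of a sum of squared Hodge norms. Hu, Lü and Zuo [HLZ] prove a sharp Schwarz lemma for Hodge norms, in which the extremal case is a symmetric power of the uniformizing variation.

**0.5.** The proof has two main points. First, we weight the Hodge components of a flat vector by the inverses of the binomial coefficients which occur on an irreducible $\mathrm{SL}(2)$-orbit. The critical negative power of this norm is superharmonic on every horizontal disc. Second, on a non-compact base, volume could accumulate in the cusps without producing elements of Γ. We exclude this by inserting, in a monotonicity formula of Lelong–Demailly type ([Dem], Chapter III), a small power of a section of the Griffiths bundle which vanishes at infinity.

We do not decide whether the logarithm is needed on a non-compact base, and we do not treat the case of equality when $d\ge2$.

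**0.6.** In §1 we state the results and give examples. In §2 we construct two plurisubharmonic functions. In §3 we prove the lower bounds. In §4 we prove the rigidity and arithmeticity theorems.

### Notation

Fix a lattice $H_{\mathbf Z}$ of rank $n$, a weight $w$, a polarization form $Q$, and Hodge indices $p_1\ge\dots\ge p_n$ with $p_1>p_n$. Let $G=\mathrm{Aut}(H_{\mathbf R},Q)$, let $D$ be the period domain, and fix $o\in D$. The Hodge norm at $F\in D$ is written $|\ |_F$. Put
$$k_r=\sum_{i\le r}(p_i-p_{n+1-i})=\sum_{i\le r}(2p_i-w)>0\qquad(1\le r<n).$$
The Hodge indices of $\bigwedge^rH_{\mathbf C}$ lie in an interval of length $k_r$. For $g\in G$ put
$$h(g)=\max_{1\le r<n}\|\textstyle\bigwedge^r g\|^{2/k_r},$$
where the operator norms are taken for $|\ |_o$. We have $h\ge1$, $h(g^{-1})=h(g)$ and $h(gg')\le h(g)h(g')$. Put $h(go)=h(g)$. The sets
$$G(q)=\{g\in G\mid h(g)\le q\},\qquad D(q)=\{F\in D\mid h(F)\le q\}$$
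are compact.

On a horizontal disc with coordinate $z$, we write $\theta$ for the Higgs field evaluated on $\partial/\partial z$, and $\theta^*$ for its adjoint. Let $\omega$ be the curvature form of the Griffiths bundle $L=\bigotimes_p\det F^p$. On such a disc, $\omega=\mathrm{tr}(\theta\theta^*)\,i\,dz\wedge d\bar z$. The volume of a horizontal subvariety of dimension $d$ means the integral of $\omega^d$.

Let $X$ be a connected smooth quasi-projective variety with a polarized integral variation of Hodge structure of the above type. Let $\Gamma\subset G$ be the monodromy group, let $\tilde X\to X$ be the corresponding Galois covering with group Γ, and let $\Phi:\tilde X\to D$ be the period map. Put $N(q)=\#(\Gamma\cap G(q))$.

The letters $c,C$ denote positive constants which may change from line to line.

## §1. Statements and examples

### §1.1. The results

**Theorem 1.1.1.** *Let $d\ge1$ be the generic rank of Φ. There are $c>0$ and $A\ge0$ such that*
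$$N(q)\ge c\,q^d(\log q)^{-A}\qquad(q\ge2).$$
*If $X$ is projective, we can take $A=0$.*

In particular, Γ has at least $R^{2d/(p_1-p_n)-o(1)}$ elements of norm at most $R$.

**Theorem 1.1.2.** *For each $d\ge1$ there is $c>0$, depending only on $D$ and $d$, with the following property. Let $q\ge2$. Let $Z$ be a closed horizontal analytic subset, of pure dimension $d$, of an open neighborhood of $D(q)$, and assume $o\in Z$. Then*
$$\mathrm{vol}(Z\cap D(q))\ge c\cdot\mathrm{mult}_o(Z)\cdot q^d.$$

**Theorem 1.1.3.** *Assume that $X$ is a curve, that Φ is not constant, and that $N(q)=q^{1+o(1)}$. Let $M$ be the identity component of the Zariski closure of Γ. Then there is a surjection of real algebraic groups $M\to\mathrm{PGL}(2)$ which maps a subgroup of finite index of Γ isomorphically onto a lattice.*

**Theorem 1.1.4.** *Assume that the Hodge numbers are $h^{1,0}=h^{0,1}=m\ge2$ and that the generic rank of Φ is greater than $m^2/2$. Then Γ has finite index in $\mathrm{Aut}(H_{\mathbf Z},Q)$.*

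These are proved in §3.3, §3.2, §4.1 and §4.2, respectively.

### §1.2. Examples

**Example I.** Let $X$ be a product of $d$ modular curves. Take the direct sum of the $w$-th symmetric powers of the $d$ variations of weight one. Then $h(\gamma_1,\dots,\gamma_d)\asymp\max_i\|\gamma_i\|^2$, so $N(q)\asymp q^d$. The volume of $\Phi(\tilde X)\cap D(q)$ has the same order. Hence the exponents in 1.1.1 and 1.1.2 are optimal for all $d,w\ge1$.

**Example II.** Let $X$ be a Teichmüller curve ([V]), with a level structure, whose trace field is not $\mathbf Q$. The monodromy group acts on the tautological plane through a lattice of $\mathrm{SL}(2,\mathbf R)$, with finite kernel. Hence $N(q)\le Cq$, although Γ is not arithmetic. Taking products and symmetric powers as in Example I, we obtain thin groups with $N(q)\le Cq^d$ for all $d,w\ge1$.

**Example III.** The fourteen hypergeometric variations with Hodge numbers $(1,1,1,1)$ have Zariski dense monodromy in $\mathrm{Sp}(4)$ ([BH]), and seven of them are thin ([BrT]). By 1.1.1, each of these groups has at least $R^{2/3-o(1)}$ elements of norm at most $R$. By 1.1.3, the abscissa of convergence of $\sum_\gamma\|\gamma\|^{-s}$ is strictly greater than $2/3$.

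## §2. Two plurisubharmonic functions

### §2.1. A weighted Hodge norm

**2.1.1.** Consider a polarized complex variation on a disc, with Hodge indices in an interval of length $k\ge1$. Number the Hodge components from $0$ to $k$, so that $\theta$ lowers the index by one. For a non-zero flat section $v=\sum v_j$, put
$$B(v)=\sum_{j=0}^k c_j|v_j|^2,\qquad c_j=\binom kj^{-1}.$$
For $0\le j<k$, put $w_j=c_j+c_{j+1}$ and $\lambda_j=(k-j)/(k+1)$.

**Proposition 2.1.2.** *Let $f=k^{-1}\log B(v)$ and $t=(k+1)f_z$. Then*
$$kB(v)\,(f_{z\bar z}-|f_z|^2)=\sum_{j=0}^{k-1}w_j\Big(|\theta v_{j+1}+t\lambda_jv_j|^2+|\theta^*v_j+\bar t(1-\lambda_j)v_{j+1}|^2\Big).$$
*In particular, $B(v)^{-1/k}$ is superharmonic.*

*Proof.* Let $\nabla^0$ be the Chern connection of the Hodge bundles. Flatness gives $\nabla^0_zv_j=-\theta v_{j+1}$ and $\nabla^0_{\bar z}v_j=-\theta^*v_{j-1}$. Put $a_j=(\theta v_{j+1},v_j)$, with $a_{-1}=a_k=0$. Since $\theta$ is holomorphic,
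$$\partial_z|v_j|^2=-a_j-a_{j-1},\qquad \partial_{\bar z}a_j=-|\theta v_{j+1}|^2-|\theta^*v_j|^2.\tag1$$
Writing $B=B(v)$, we get
$$B_z=-\sum w_ja_j,\qquad B_{z\bar z}=\sum w_j(|\theta v_{j+1}|^2+|\theta^*v_j|^2).$$
We have $w_j\lambda_j=c_j$ and $w_j(1-\lambda_j)=c_{j+1}$. Therefore
$$\sum_j w_j\big(\lambda_j^2|v_j|^2+(1-\lambda_j)^2|v_{j+1}|^2\big)=\frac{k}{k+1}B.$$
As $t=\frac{k+1}{k}B_z/B$, the right hand side of the asserted formula equals
$$B_{z\bar z}-2\,\mathrm{Re}(\bar tB_z)+\frac{k}{k+1}|t|^2B=B_{z\bar z}-\frac{k+1}{k}\frac{|B_z|^2}{B}.$$
This is the left hand side. ∎

**2.1.3.** *Remark.* Take the $\mathrm{SL}(2)$-orbit $\mathrm{Sym}^k$ on the upper half plane $\mathfrak h$, and the vector $v$ fixed by the translations. Then $|v_j|^2$ is proportional to $\binom kj(\mathrm{Im}\,z)^{-k}$, so $B(v)^{-1/k}$ is proportional to $\mathrm{Im}\,z$. Thus the exponent $1/k$ cannot be increased.

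### §2.2. The functions $u$ and $u'$

**2.2.1.** For $1\le r<n$, let $(e_{r,i})_i$ be an orthonormal basis of $\bigwedge^rH_{\mathbf C}$ for $|\ |_o$. Let $B_F$ be the form of 2.1.1 on $\bigwedge^rH_{\mathbf C}$ at $F$, with $k=k_r$. Define smooth functions on $D$ by
$$u_r(F)=\frac1{k_r}\log\sum_iB_F(e_{r,i}),\qquad u=\log\sum_re^{u_r},\qquad u'(F)=\sum_r\log\sum_i|e_{r,i}|_F^2 .$$
They do not depend on the chosen bases. For $F=go$, the sum $\sum_i|e_{r,i}|_F^2$ is the squared Hilbert–Schmidt norm of $\bigwedge^rg^{-1}$. Hence
$$c\,h\le e^u\le C\,h,\qquad u'\ge0.\tag1$$

**Proposition 2.2.2.** *On every horizontal disc, the following hold, with constants depending only on $D$.*

(i) *$i\partial u\wedge\bar\partial u\le i\partial\bar\partial u\le C\omega$. The first inequality is strict wherever $\theta\ne0$.*

(ii) *$c\,\omega\le i\partial\bar\partial u'\le C\omega$ and $i\partial u'\wedge\bar\partial u'\le C\omega$.*

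*Proof.* The bounds by $C\omega$ follow from 2.1.2 (1).

We prove the rest of (i). With $\pi_r=e^{u_r-u}$, we have
$$u_{z\bar z}-|u_z|^2=\sum_r\pi_r\big((u_r)_{z\bar z}-|(u_r)_z|^2\big)+2\sum_r\pi_r|(u_r)_z-u_z|^2.\tag1$$
Apply 2.1.2 to the flat section $(e_{r,i})_i$ of a direct sum of copies of $\bigwedge^rH_{\mathbf C}$. This shows that all terms are non-negative. Suppose that the term of the first sum with $r=1$ vanishes at a point. Then $\theta\,\mathrm{pr}_{j+1}=-t\lambda_j\mathrm{pr}_j$ there for all $j$, where the $\mathrm{pr}_j$ are the Hodge projectors of $H_{\mathbf C}$. Restricting the equation for $j=0$ to the image of $\mathrm{pr}_0$ gives $t=0$. Hence $\theta=0$.

We prove the lower bound in (ii). Let $v$ be flat, of norm $1$ at the point considered, and put $a=(\theta v,v)$. By 2.1.2 (1),
$$(\log|v|^2)_{z\bar z}=2|\theta v-av|^2+2|\theta^*v-\bar av|^2.\tag2$$
Let $F$ be the image of the point. Take a basis $f_1,\dots,f_n$ of $H_{\mathbf C}$, orthonormal at $o$ and orthogonal at $F$, with $|f_1|_F\ge\dots\ge|f_n|_F$. Let $(\theta_{ij})$ be the matrix of $\theta$ in the basis $f_i/|f_i|_F$.

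Apply (2) to the normalized tuple of all products $f_{i_1}\wedge\dots\wedge f_{i_r}$ with $i_1<\dots<i_r$. The entry $f_1\wedge\dots\wedge f_r$ carries at least the fraction $\binom nr^{-1}$ of the squared norm. Keeping only this entry, we get
$$\Big(\log\sum_i|e_{r,i}|^2\Big)_{z\bar z}\ge2\binom nr^{-1}\sum_{i\le r<j}(|\theta_{ij}|^2+|\theta_{ji}|^2).$$
Summing over $r$ gives $u'_{z\bar z}\ge c\sum_{i\ne j}|\theta_{ij}|^2$. The nilpotent matrices of norm $1$ form a compact set containing no diagonal matrix. Since $\theta$ is nilpotent, the last sum is at least $c\,\mathrm{tr}(\theta\theta^*)$. ∎

The function $u$ has the optimal gradient bound, but its Levi form may degenerate at infinity. A small multiple of $u'$ corrects this.

**Corollary 2.2.3.** *There is $b>0$ such that, for $0<\varepsilon\le1$, the function $U=(u+\varepsilon u')/(1+b\varepsilon)$ satisfies*
$$i\partial U\wedge\bar\partial U\le i\partial\bar\partial U,\qquad c\,\varepsilon\omega\le i\partial\bar\partial U\le C\omega$$
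*on every horizontal disc. Here $c$ and $C$ are independent of $\varepsilon$.*

*Proof.* By 2.2.2 (ii), we can choose $b$ with $|u'_z|^2\le b\,u'_{z\bar z}$. The Cauchy–Schwarz inequality gives
$$|u_z+\varepsilon u'_z|^2\le(1+b\varepsilon)(|u_z|^2+\varepsilon b^{-1}|u'_z|^2)\le(1+b\varepsilon)(u+\varepsilon u')_{z\bar z}.$$
This is the first inequality. The others follow from 2.2.2. ∎

## §3. Lower bounds

### §3.1. Monotonicity with a weight

**Proposition 3.1.1.** *Let $Z$ be a reduced complex space of pure dimension $d\ge1$. Let $U$ and $\sigma$ be smooth functions on $Z$, with $U$ bounded below, and put $\alpha=i\partial\bar\partial U$. Let $0\le\kappa\le1/4$ and $T_1\in\mathbf R$. Assume the following.*

(1) *$i\partial U\wedge\bar\partial U\le\alpha$ and $i\partial\bar\partial\sigma\ge-\kappa\alpha$ on the regular part of $Z$.*

(2) *The set $\{U\le T_1,\ \sigma\ge-R\}$ is compact for every $R$.*

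(3) *$I(T):=\int_{\{U<T\}}e^\sigma\alpha^d$ is finite for $T=T_1$.*

*Then, for $T_0\le T_1-1$,*
$$I(T_1)\ge\tfrac18\,e^{(d-2\kappa)(T_1-T_0-1)}\,I(T_0).$$

*Proof.* Let $T\le T_1$ and $\eta>0$, and put $\varphi=(T-U)_+^{2+\eta}$, a function of class $C^2$. Choose smooth convex functions $\chi$ on $\mathbf R$ which vanish near $-\infty$, satisfy $0\le\chi,\chi'\le\exp$, and tend pointwise to $\exp$. By (2), the supports of $\varphi$ and $\chi(\sigma)$ have compact intersection. Stokes' theorem and (1) give
$$\int\chi(\sigma)\,i\partial\bar\partial\varphi\wedge\alpha^{d-1}=\int\varphi\,i\partial\bar\partial\chi(\sigma)\wedge\alpha^{d-1}\ge-\kappa\int\varphi\,e^\sigma\alpha^d.$$
The form $i\partial U\wedge\bar\partial U$ has rank at most one and is bounded by $\alpha$. So $i\partial U\wedge\bar\partial U\wedge\alpha^{d-1}\le\alpha^d/d$, and
$$i\partial\bar\partial\varphi\wedge\alpha^{d-1}\le(2+\eta)\Big(\frac{1+\eta}{d}(T-U)_+^\eta-(T-U)_+^{1+\eta}\Big)\alpha^d.$$

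Put $J(T)=\int(T-U)_+^2e^\sigma\alpha^d$. Then $J'$ is locally Lipschitz, and $J''=2I$ almost everywhere. Let $\chi\to\exp$ and $\eta\to0$. By (3) and dominated convergence,
$$2I\ge dJ'-d\kappa J\qquad\text{on }(-\infty,T_1].\tag4$$
Let $a$ be the larger root of $a^2-da+d\kappa=0$. Then $a\ge d-2\kappa\ge1/2$. By (4), almost everywhere,
$$(J'-aJ)'\ge(d-a)(J'-aJ).$$
Since $J$ vanishes near $-\infty$, it follows that $J'\ge aJ$. Using (4) again, we get $2I\ge a^2J$. Therefore
$$I(T_1)\ge\tfrac18J(T_1)\ge\tfrac18e^{a(T_1-T_0-1)}J(T_0+1).$$
Finally, $J(T_0+1)\ge I(T_0)$. ∎

### §3.2. Volumes

**3.2.1.** We prove Theorem 1.1.2. Fix $T_0>u(o)$ and a small coordinate ball $V$ about $o$, relatively compact in $\{u<T_0\}$ and contained in $D(2)$.

On $V$, both $\omega$ and $i\partial\bar\partial u$ dominate a fixed multiple of the Euclidean form in the horizontal directions. For the latter form this follows from 2.2.2 (i), since every horizontal vector is tangent to a horizontal disc. Lelong's inequality ([Dem], Chapter III) now shows that the integrals of $\omega^d$ and of $(i\partial\bar\partial u)^d$ over $Z\cap V$ are at least $c\cdot\mathrm{mult}_o(Z)$. This proves the theorem for bounded $q$.

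For large $q$, put $T_1=\log q-C$, so that $\{u\le T_1\}\subset D(q)$ by 2.2.1 (1). Apply 3.1.1 with $U=u$, $\sigma=0$ and $\kappa=0$. Since $i\partial\bar\partial u\le C\omega$, we obtain
$$\mathrm{vol}(Z\cap D(q))\ge c\,I(T_1)\ge c\cdot\mathrm{mult}_o(Z)\,q^d.\qquad∎$$

### §3.3. Monodromy groups

We prove Theorem 1.1.1.

**3.3.1.** Replacing Γ by a subgroup does not increase $N(q)$. Conjugating Γ, or changing $o$, changes $h$ by a bounded factor. So we may first restrict to a general smooth locally closed subvariety of dimension $d$, and then pass to a finite étale cover. Thus we assume:

- $\dim X=d$ and Φ is generically immersive;
- $X=\bar X\smallsetminus E$, with $\bar X$ smooth and projective and $E$ a normal crossing divisor;
- the local monodromy along $E$ is unipotent.

If the original base is projective, we can arrange that $E=\emptyset$.

Let $1_E$ be the canonical section of $\mathcal O(E)$. Choose a smooth metric with $\|1_E\|\le1$, and put $y=1-\log\|1_E\|$. We use the following known facts.

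(a) There is $A_0>0$ such that every $x\in X$ has a lift $\tilde x$ with $h(\Phi(\tilde x))\le Cy(x)^{A_0}$. Local generators of the canonical extension $\bar L$ of $L$ have Hodge norm $O(y^{A_0})$. Both statements follow from the norm estimates given by the $\mathrm{SL}(2)$-orbit theorem ([Sc], and [CKS], §5).

(b) The form $\omega$ is bounded near $E$ by a form of Poincaré type ([GS1], [G]). Hence $\int_X\omega^d<\infty$.

(c) Since Φ is generically immersive, $\bar L$ is big ([G]; see also [BBT], §6).

**3.3.2.** Assume first that $E=\emptyset$. Then $u\circ\Phi$ is proper on $\tilde X$. Apply 3.1.1 with $Z=\tilde X$, $U=u\circ\Phi$ and $\sigma=\kappa=0$. By 2.2.2 (i), $I(T_0)>0$ for some $T_0$, so $I(T)\ge ce^{dT}$ for large $T$. On the other hand, $\{U<T\}$ meets each fiber of $\tilde X\to X$ in at most $N(Ce^T)$ points. Hence $I(T)\le CN(Ce^T)$, and the theorem holds with $A=0$.

**3.3.3.** Now let $E$ be arbitrary. By (c) and Kodaira's lemma, some power $\bar L^{\otimes l}$ has a non-zero section $s$ vanishing on $E$. Put
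$$X^\circ=\{s\ne0\},\qquad\delta=-l^{-1}\log|s|^2,$$
where $|s|$ is the Hodge norm. By (a), $|s|^2\le C\|1_E\|^2y^{2lA_0}$. After rescaling $s$, we therefore have on $X^\circ$
$$\delta\ge1,\qquad y\le C\delta,\qquad i\partial\bar\partial\delta=\omega,$$
and $\delta$ is proper.

Let $Z$ be the inverse image of $X^\circ$ in $\tilde X$, and let $T$ be large. On $Z$, take the pull-back $U$ of the function in 2.2.3 with $\varepsilon=1/T$, and put $\sigma=-\delta/T^2$. Then
$$i\partial\bar\partial\sigma=-T^{-2}\omega\ge-\kappa\alpha,\qquad\kappa=C/T.$$
So condition (1) of 3.1.1 holds. Since $u'\ge0$, the inequality $U\le T$ implies $u\le T+b$. Condition (2) with $T_1=T$ follows, because $\delta$ is proper and Γ is discrete.

**3.3.4.** We bound $I(T)$ from above. This will also verify condition (3).

Let $x\in X^\circ$ and let $\tilde x$ be as in (a). If $U(\gamma\tilde x)<T$, then
$$h(\gamma)\le h(\Phi(\gamma\tilde x))\,h(\Phi(\tilde x))\le Ce^T\delta(x)^{A_0}.$$
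Since $\alpha\le C\omega$, we get
$$I(T)\le C\int_{X^\circ}e^{-\delta/T^2}\,N(Ce^T\delta^{A_0})\,\omega^d.$$
Counting all integral matrices gives $N(q)\le Cq^{A_1}$ for some $A_1$. Where $\delta>T^4$, the integrand is therefore at most
$$C\exp(-\delta^{1/2}+A_1\delta^{1/4})\,\delta^{A_0A_1}\le C.$$
Where $\delta\le T^4$, it is at most $N(Ce^TT^{4A_0})$. By (b),
$$I(T)\le C\,N(Ce^TT^{4A_0}).\tag1$$

**3.3.5.** We bound $I(T)$ from below. Fix a non-empty relatively compact open subset of $Z$ on which Φ is immersive. On this set, uniformly in $T\ge1$, the functions $U$ and $\sigma$ are bounded and
$$\alpha\ge(1+b)^{-1}i\partial\bar\partial(u\circ\Phi)>0.$$
Hence $I(T_0)\ge c$, with $T_0$ and $c$ independent of $T$. Since $\kappa T$ is bounded, 3.1.1 gives $I(T)\ge ce^{dT}$. Together with 3.3.4 (1), this yields
$$N(Ce^TT^{4A_0})\ge c\,e^{dT}$$
for all large $T$. Theorem 1.1.1 follows, with $A=4dA_0$. ∎

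## §4. Rigidity and arithmeticity

### §4.1. The case of equality over a curve

We prove Theorem 1.1.3. The limit measure in 4.1.4 is a form of Patterson's construction [P]. The use of free subgroups near the identity follows Carrière and Ghys [CG].

**4.1.1.** After passing to a finite cover, we may assume that Γ is torsion free and contained in $M$. The group $M$ is semisimple ([D], 4.2.9), and it is non-trivial by 1.1.1.

By a *free pair* we mean two elements which freely generate a free group. By Tits [T], a subgroup of Γ containing no free pair is virtually solvable.

Fix $x_0\in\tilde X$. For a non-zero $\xi=(\xi_r)\in\prod_r\mathrm{End}(\bigwedge^rH_{\mathbf C})$, put
$$\Psi_\xi(x)=\Big(\sum_r\Big(\sum_iB_{\Phi(x)}(\xi_re_{r,i})\Big)^{1/k_r}\Big)^{-1}\qquad(x\in\tilde X).$$
By 2.1.2 and 2.2.2 (1), applied to the indices $r$ with $\xi_r\ne0$, this function is superharmonic. It depends continuously on $\xi$, together with its derivatives in $x$.

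Let $\Xi$ be the compact set $\{\xi\mid\Psi_\xi(x_0)=1\}$. The group Γ acts on $\Xi$ by left multiplication followed by a rescaling $\xi_r\mapsto a^{k_r/2}\xi_r$ with $a>0$. We have
$$\Psi_{\gamma\xi}(x)=\Psi_\xi(\gamma^{-1}x)/\Psi_\xi(\gamma^{-1}x_0).$$
Let $\Xi_0\subset\Xi$ be the closed invariant subset where $\Psi_\xi$ is harmonic. Put
$$\omega_\xi=i\,\partial\log\Psi_\xi\wedge\bar\partial\log\Psi_\xi .$$

**Lemma 4.1.2.** *If $\xi\in\Xi_0$, then $\Psi_\xi=B(v)^{-1/k_r}$ for some $r$ and some $v\in\bigwedge^rH_{\mathbf C}$.*

*Proof.* Put $f=-\log\Psi_\xi$. Choose a non-zero vector $v=\xi_re_{r,i}$, and put $k=k_r$. Since $f_{z\bar z}=|f_z|^2$, all the terms in 2.2.2 (1) and in 2.1.2 vanish. Thus
$$\theta v_{j+1}=-t\lambda_jv_j,\qquad\theta^*v_j=-\bar t(1-\lambda_j)v_{j+1},\qquad t=(k+1)f_z.\tag1$$
Where $t\neq0$, adjointness gives $\lambda_j|v_j|^2=(1-\lambda_j)|v_{j+1}|^2$. So the $k+1$ numbers $c_j|v_j|^2$ are equal there. At every point we therefore have
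$$B(v)_z=t\sum_{j<k}c_j|v_j|^2=kf_zB(v).$$
Hence $B(v)$ is a constant multiple of $e^{kf}$, and we rescale $v$. ∎

**Lemma 4.1.3.** *There are only finitely many forms $\omega_\xi$ with $\xi\in\Xi_0$.*

*Proof.* Assume $\omega_\xi\ne0$, and keep the notation of 4.1.2. Let $\mathcal A$ be the subalgebra of $\mathrm{End}(\bigwedge^rH_{\mathbf C})$ generated by the Hodge projectors at all points of $\tilde X$. It contains $\theta$ and $\theta^*$, because these are sums of Hodge components of derivatives of the projectors.

On a small disc where $t\ne0$, let $S$ be the span of $v_0,\dots,v_k$. By 4.1.2 (1), it is a flat subbundle, that is, a constant subspace. It is stable under the Hodge projectors on that disc, and hence everywhere by real analyticity. By 4.1.2 (1) again, $S$ is a simple $\mathcal A$-module, and
$$\mathrm{tr}_S(\theta\theta^*)=|f_z|^2\sum_{j=0}^{k-1}(k-j)(j+1).$$
This identity also holds everywhere by real analyticity. Thus $\omega_\xi$ is determined by $r$ and the isomorphism class of the simple $\mathcal A$-module $S$. There are finitely many such classes. ∎

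**4.1.4.** Let $\xi^0\in\Xi$ be the rescaled tuple of identity maps, and put $\Psi=\Psi_{\xi^0}$. Then $\Psi(\gamma^{-1}x_0)\asymp h(\gamma)^{-1}$. By the hypothesis on $N(q)$, the sum
$$P(a)=\sum_{\gamma\in\Gamma}\Psi(\gamma^{-1}x_0)^a$$
is finite for $a>1$. Put $\mu_a(\gamma)=\Psi(\gamma^{-1}x_0)^a/P(a)$, and let $\nu_a$ be the image of $\mu_a$ under $\gamma\mapsto\gamma\xi^0$. Choose a sequence $a\downarrow1$ along which $\nu_a$ converges weakly to a probability measure $\nu$ on $\Xi$.

The function
$$\int\Psi_\xi(x)^a\,d\nu_a(\xi)=P(a)^{-1}\sum_\gamma\Psi(\gamma^{-1}x)^a$$
is Γ-invariant. Its limit $\int\Psi_\xi\,d\nu$ is therefore a positive superharmonic function on the algebraic curve $X$, and so it is constant. Hence $\nu$ is supported on $\Xi_0$.

By 4.1.3, $\Xi_0$ is partitioned into finitely many closed sets according to the value of $\omega_\xi$, and Γ permutes them. Choose one of them, $\Xi'$, with $\nu(\Xi')>0$. Its stabilizer $\Gamma'$ has finite index in Γ.

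**Claim.** *There is no free pair $\beta_1,\beta_2\in\Gamma'$ such that $|\Psi_\xi(\beta_ix_0)-1|\le1/2$ for $i=1,2$ and all $\xi\in\Xi'$.*

Suppose that there is one. Take a continuous $\chi:\Xi\to[0,1]$ equal to $1$ on $\Xi'$ and to $0$ on $\Xi_0\smallsetminus\Xi'$. Put $m_a(\gamma)=\chi(\gamma\xi^0)\mu_a(\gamma)$. Then $\sum_\gamma m_a(\gamma)\to\nu(\Xi')$, and
$$\sum_\gamma|m_a(\beta_i^{-1}\gamma)-m_a(\gamma)|=\int\big|\chi(\beta_i^{-1}\xi)\Psi_\xi(\beta_ix_0)^a-\chi(\xi)\big|\,d\nu_a\ \longrightarrow\ \int_{\Xi'}|\Psi_\xi(\beta_ix_0)-1|\,d\nu .$$
The limit is at most $\nu(\Xi')/2$. On the other hand, a set of $j$ vertices in a $4$-regular forest has at least $2j$ boundary edges. Applying this to the level sets of $m_a$, we get
$$\sum_{i=1}^2\sum_\gamma|m_a(\beta_i^{-1}\gamma)-m_a(\gamma)|\ge2\sum_\gamma m_a(\gamma).$$
This gives $\nu(\Xi')\ge2\nu(\Xi')$, a contradiction.

**4.1.5.** The group $\Gamma'$ contains a free pair. So, by the Claim, the common form $\omega_\xi$ for $\xi\in\Xi'$ is not zero.

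On the universal cover of $X$, each $\Psi_\xi$ with $\xi\in\Xi'$ is the imaginary part of a non-constant holomorphic map to $\mathfrak h$. These maps all pull back the Poincaré form to the same form, so they differ by elements of $\mathrm{PSL}(2,\mathbf R)$. Fix one of them, $\tau$. Let $\pi'\subset\pi_1(X)$ be the inverse image of $\Gamma'$. Then $\tau$ is equivariant for a homomorphism $\rho:\pi'\to\mathrm{PSL}(2,\mathbf R)$.

The function $\log\mathrm{Im}$ is $1$-Lipschitz on $\mathfrak h$. Hence the Claim gives the following.

(∗) There is a neighborhood $W$ of $1$ in $\mathrm{PSL}(2,\mathbf R)$ such that the image of $\rho^{-1}(W)$ in $\Gamma'$ contains no free pair.

We draw four consequences.

*The image of $\rho$ is not solvable.* Otherwise some term of the derived series of $\pi'$ lies in $\ker\rho$. Its image in $\Gamma'$ is Zariski dense in $M$, which contradicts (∗).

*The map $\rho$ factors through $\Gamma'$.* The kernel of $\pi'\to\Gamma'$ preserves $\mathrm{Im}\,\tau$, so it acts by real translations. If it acted non-trivially, then by normality $\rho(\pi')$ would fix $\infty$ and would be solvable.

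*The map $\rho$ is injective on $\Gamma'$.* By (∗), its kernel is virtually solvable. The Zariski closure of this kernel is normal in $M$, hence finite. Since $\Gamma'$ is torsion free, the kernel is trivial.

*The image is discrete.* A non-solvable subgroup of $\mathrm{PSL}(2,\mathbf R)$ is discrete or dense. A dense subgroup contains a free pair in every neighborhood of $1$ ([CG], [BG]), and this is excluded by (∗).

Now $\tau$ descends to a non-constant holomorphic map from a finite cover of $X$ to $Y=\rho(\Gamma')\backslash\mathfrak h$. By the big Picard theorem for hyperbolic Riemann surfaces, it extends across each puncture, with value a point or a cusp of $Y$. The extended map is open and has compact image. So $Y$ becomes compact after adding finitely many cusps, and $\rho(\Gamma')$ is a lattice.

**4.1.6.** It remains to extend $\rho$ to $M$. By 4.1.2, $(\mathrm{Im}\,\tau)^{-k}=B(v)$ for a flat vector $v$ and some $k=k_r$. Let $\mathcal V$ be the real span of the $\Gamma'$-translates of this function.

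On one hand, $\mathcal V$ is a quotient of the real $\Gamma'$-module generated by $v\otimes\bar v$. Since $\Gamma'$ is Zariski dense in $M$, it is an algebraic representation of $M$.

On the other hand, the translates have the form $|c\tau+e|^{2k}(\mathrm{Im}\,\tau)^{-k}$ with $(c,e)\in\mathbf R^2$. So $\Gamma'$ acts on $\mathcal V$ through the irreducible representation $\mathrm{Sym}^{2k}\circ\rho$.

Since $\mathrm{Sym}^{2k}$ embeds $\mathrm{PGL}(2)$ as a closed subgroup, we obtain a surjection $M\to\mathrm{PGL}(2)$ extending $\rho$. This proves Theorem 1.1.3. ∎

### §4.2. Families of abelian varieties

**4.2.1.** We prove Theorem 1.1.4. Here $G\simeq\mathrm{Sp}(2m,\mathbf R)$. Let $K$ be the maximal compact subgroup preserving $|\ |_o$. Write the singular values of $g\in G$ as $a_i^{\pm1}$, with $a_1\ge\dots\ge a_m\ge1$. Then $h(g)=a_1^2$. In Cartan coordinates, the Haar measure is bounded by $C\prod_ia_i^{2(m+1-i)}\,da_i/a_i$.

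We use the following estimate ([O], Theorem 1.1, applied to the system of long roots). Let $m\ge2$, let $\pi$ be a unitary representation of $G$ without non-zero invariant vectors, and let $\varphi$ be a $K$-invariant vector. Then, for every $\eta>0$,
$$|\langle\pi(g)\varphi,\varphi\rangle|\le C_\eta\|\varphi\|^2\prod_ia_i^{-1+\eta}.$$

**4.2.2.** Suppose that Γ has infinite index. Then $\Gamma\backslash G$ has infinite volume, and the estimate applies to $L^2(\Gamma\backslash G)$. Take
$$\varphi(\Gamma x)=\sum_{\gamma\in\Gamma}1_{G(2)}(\gamma x).$$
For $\gamma\in G(q)$ and $x\in G(2)$, we have $x^{-1}\gamma^{-1}G(2)\subset G(4q)$. Unfolding therefore gives
$$N(q)\,\mathrm{vol}(G(2))^2\le\int_{G(4q)}\langle\pi(g)\varphi,\varphi\rangle\,dg\le C_\eta\,q^{(m^2+m\eta)/2}.$$
By Theorem 1.1.1, the generic rank of Φ is at most $m^2/2$. This contradicts the hypothesis. ∎

**4.2.3.** *Remark.* The products of an elliptic curve with an abelian variety of dimension $m-1$ form a family with $m(m-1)/2+1$ moduli, whose monodromy has infinite index in $\mathrm{Sp}(2m,\mathbf Z)$. So the leading term $m^2/2$ in Theorem 1.1.4 is optimal.
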